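# On the strongly coupled elliptic modular magnet and the staircase of unitary minimal models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the elliptic version of the Baxter operator of the modular XXZ magnet and the lattice Sinh-Gordon model, at complex conjugate nomes. It is the transfer matrix of a spin model with positive weights. We prove that, as the nomes approach the unit circle, its torus partition function converges on successive exponential length scales to the diagonal modular invariants of the unitary minimal models. For this lattice model, Zamolodchikov's staircase conjecture thus holds for the whole spectrum, with multiplicities. No assumption is made on the Bethe roots.

## 1 Introduction

Separation of variables turns the spectral problem of an integrable chain into a scalar $T$–$Q$ equation. For the modular XXZ magnet and the lattice Sinh-Gordon model, this reduction was proposed by Bytsko and Teschner [5], and its unitarity was proved by Derkachov, Kozlowski and Manashov [9]. Its aim is to find the spectrum of a long chain and the field theory behind it. The predictions for that spectrum [15, 23, 25] rest on assumptions about the zeros of the $Q$-function.

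The question is most striking at strong coupling, where the two periods of the modular double are complex conjugate. The Sinh-Gordon model then becomes Al. Zamolodchikov's staircase model [24]. He observed that its ground state energy, as a function of the volume, has long plateaux at the central charges
$$c=1-\frac{6}{m(m+1)},\qquad m=3,4,\dots$$
He proposed that one renormalisation trajectory visits all the unitary minimal models $\mathcal M_m$. Later evidence comes from perturbation theory [14], a few twisted states [11] and form factors [10]. The lattice equations at strong coupling were studied, under conjectures on the ground state, in [19].

If the proposal is right, the entire spectrum on each plateau must be that of $\mathcal M_m$. We know of no derivation of this. The usual route from functional relations to conformal weights [13] needs the zeros of every eigenvalue and a completeness statement, and neither is available here.

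This paper proves the statement for the elliptic form of the model, due to Bazhanov and Sergeev [2]. Its transfer matrix degenerates into the Baxter operator of the modular magnet, but its spins are compact. Our main result, Theorem 5.1, gives the limit of the torus partition function as
$$\tfrac12\sum_{r=1}^{m-1}\sum_{s=1}^{m}|\chi_{r,s}(\tau)|^2 ,$$
where $m$ decreases by one each time the logarithm of the size grows by a fixed large amount. Every $m\ge3$ occurs.

The proof never locates a zero. The functional relations attach Kac labels to each low-lying eigenvalue and fix its conformal weights modulo integers. Exchanging the two directions of the torus then fixes the multiplicities. Several ideas are borrowed:

- triangularisation of the Lax matrices [7, 17];
- the dilogarithm method [13], used here with the extended dilogarithm [16];
- defect lines [18] and their realisation by shifted rapidities [8];
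- the splitting into light and heavy states [12].

Section 2 sets up the model and its functional relations. Section 3 describes the low-lying eigenvalues, and Section 4 counts them. Section 5 contains the theorem. Notations and special functions are collected in two appendices.

## 2 The elliptic modular magnet

### 2.1 The model

Fix $\gamma\in(0,\pi)$ with $\gamma/\pi$ irrational. For $\varepsilon>0$ set
$$\mathsf p=\bar{\mathsf q}=e^{-\varepsilon+i\gamma},\quad \rho=e^{-\varepsilon},\quad K=\frac{\pi^2}{\varepsilon},\quad \delta=\frac{\gamma K}{2\pi},\quad \eta=\frac{i\pi}2,\quad \omega=\eta+\delta,\quad\omega'=\eta-\delta,$$
and $z(u)=\sqrt\rho\,e^{i\pi u/K}$. We write $f^\pm(\theta)=f(\theta\pm\eta)$, and "the strip" means $|\Im\theta|\le\pi/2$.

Spins lie on the unit circle. With $\Gamma$ and $\kappa$ as in Appendix B, the measure and the weight are
$$d\mu(x)=\frac{(\mathsf p;\mathsf p)_\infty(\mathsf q;\mathsf q)_\infty}{\Gamma(x^{\pm2})}\frac{dx}{4\pi i x},\qquad W_u(x,y)=\frac{\Gamma(z(u)x^{\pm1}y^{\pm1})}{\kappa(u)} .$$
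The measure is positive, $\overline{W_u}=W_{-\bar u}$, and $W_u>0$ for imaginary $u$ inside the strip. The elliptic beta integral [21] is the star-triangle relation [2]
$$\int W_a(x_1,y)W_b(x_2,y)W_c(x_3,y)\,d\mu(y)=W_{-a}(x_2,x_3)W_{-b}(x_1,x_3)W_{-c}(x_1,x_2),\tag{2.1}$$
valid for $a+b+c=-\eta$ and $\Im a,\Im b,\Im c>-\pi/2$.

On a torus, draw $2N$ vertical lines with real rapidities $\xi_i$ and $2M$ horizontal lines with rapidities $\theta_j$. Put spins on the black faces of the resulting chessboard. The crossing $(i,j)$ couples two spins with weight $W_{(-1)^{i+j}(\theta_j-\xi_i)}$. Let $Z(\xi;\theta)$ be the partition function. We call the list $\xi$ a *chain*. Its transfer matrix is
$$T(\theta)(x,y)=\prod_{k=1}^N W_{\theta-\xi_{2k-1}}(x_k,y_k)\,W_{\xi_{2k}-\theta}(y_k,x_{k+1}),\qquad \mathbf T(\theta)=\begin{pmatrix}0&T(\theta)\\T(\bar\theta)^*&0\end{pmatrix}.$$

**Proposition 2.1.** *The $\mathbf T(\theta)$ commute. Their non-zero eigenvalues form pairs $\pm Q(\theta)$, holomorphic inside the strip, real on $\mathbb R$, with $Q(\theta+K)=\varpi Q(\theta)$ and $\varpi=\pm1$. Summing over pairs,*
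$$Z(\xi;\theta)=\sum_Q\prod_jQ(\theta_j).$$
*For real rapidities,*
$$Z(\xi;\theta)=Z(\theta;\xi)=Z(-\theta;-\xi).\tag{2.2}$$

*Proof.* Commutation is Baxter's argument [1]. For small $\Im(\theta-\theta')>0$, multiply the kernel of two consecutive rows by $W_{\eta-\theta+\theta'}(x_1,x_1')$. Two uses of (2.1) move this factor by one site and exchange $\theta$ and $\theta'$ there. Go round the ring, then continue analytically.

The operators are Hilbert–Schmidt, and self-adjoint for real $\theta$, which gives the spectral sum. The shift by $K$ multiplies $\mathbf T$ by the flip $x\mapsto-x$ of all spins. Finally, $Z$ is symmetric in the $\theta_j$, so the reflections of the torus give (2.2). ∎

### 2.2 The functional relations of the model

With $\sigma$ as in Appendix B, put
$$\varphi(\theta)=\prod_{i=1}^{2N}\sigma(\theta-\xi_i),\qquad Y(\theta)=\varphi(\theta)Q(\theta+\delta)Q(\theta-\delta).$$
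Then $\varphi^+\varphi^-=1$, and $|\varphi|\le1$ in the strip.

**Proposition 2.2.** *Each $Q$ is meromorphic on $\mathbb C$ and holomorphic for $|\Im\theta|\le\pi$. There is a $K$-periodic function $t$, holomorphic for $-\pi/2<\Im\theta<\pi$, such that*
$$t(\theta)Q(\theta)=Q(\theta+\omega)+\varphi^-(\theta)Q(\theta-\omega),\qquad t(\theta+\omega')=\varphi^+(\theta)t(\theta).\tag{2.3}$$
*Moreover*
$$Q^+Q^-=1+Y.\tag{2.4}$$

*Proof.*

**• The Baxter equation.** The function $\langle u,v\rangle=\Theta(uv)\Theta(u/v)/u$ is antisymmetric, and in $v$ it lies in a fixed two-dimensional space. So $\langle u,v\rangle=\det(\mathbf v(u),\mathbf v(v))$ for a holomorphic vector $\mathbf v$.

At site $k$ put $A=z(\theta-\xi_{2k-1}-\omega)$, $B=z(\xi_{2k}-\theta-\omega)$, $x=x_k$, $x'=x_{k+1}$ and $y=y_k$. Let $w_\theta(y)$ be the product of the two weights containing $y$, without the factors $\kappa$. For $s=\pm1$,
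$$w_\theta(\mathsf p^{s/2}y)=AB\,y^{2s}\langle Ay^s,x\rangle\langle By^s,x'\rangle\,\Gamma(Ax^{\pm1}y^{\pm1})\Gamma(Bx'^{\pm1}y^{\pm1}).$$
Define a matrix difference operator by
$$L_kf(y)=\sum_{s=\pm1}\frac{s\,y^{1-2s}}{\Theta(y^2)}\,f(\mathsf p^{s/2}y)\;\mathbf v(Ay^{-s})\det\big(\mathbf v(By^{-s}),\cdot\,\big).$$
The Plücker identity gives
$$(L_kw_\theta)\mathbf v(x')=\frac{\Theta(A^2)}{B}w_{\theta-\omega}\mathbf v(x),\qquad \det\big(\mathbf v(x),(L_kw_\theta)\,\cdot\,\big)=-\frac{\Theta(B^2)}{A}w_{\theta+\omega}\det(\mathbf v(x'),\cdot\,).$$
The operator $\mathsf t(\theta)=\operatorname{tr}L_1\cdots L_N$ does not involve $x$. By the triangular form just found,
$$\mathsf t(\theta)\prod_k w_\theta=\prod_k\frac{\Theta(A_k^2)}{B_k}w_{\theta-\omega}+\prod_k\frac{-\Theta(B_k^2)}{A_k}w_{\theta+\omega}.$$
It is entire in $\theta$, and $\mathsf t(\theta+\omega')=\prod_k(-\mathsf q^{-1/2}B_k/A_k)\,\mathsf t(\theta)$.

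Let $(\psi,\psi')$ be an eigenvector. Both components are analytic near the torus of spins. Integrate the last identity against $\bar\psi(x)$. For real $\theta$ and generic $y$, some poles of the shifted kernels lie on the contours. Indenting the contours continues each integral meromorphically.

Hence $Q$ is meromorphic near the strip, and the ratio $\hat t=\mathsf t\bar\psi'/\bar\psi'$, taken at a fixed generic $y$, is entire. Put
$$t=\hat t\,\prod_k(-A_k)\Big/\prod_ig(\theta-\xi_i).$$
The identities (B.2) turn the two relations above into (2.3), which then continues $Q$ to $\mathbb C$.

**• The Wronskian is constant.** Let $X=Q^+Q^--Y$. By (2.3),
$$X(u+\tfrac\omega2)-X(u-\tfrac\omega2)=Q(u+\tfrac{\omega'}2)Q(u-\tfrac{\omega'}2)\big[t(u+\tfrac{\omega'}2)-\varphi(u+\tfrac\omega2)t(u-\tfrac{\omega'}2)\big]=0 .$$
Since $X$ is real on $\mathbb R$, it also has period $\bar\omega$, hence $2\delta$. It has period $K$ as well, and $\delta/K$ is irrational. So $X$ is constant.

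**• The constant is 1.** The operator with kernel $W_u$, acting on analytic functions invariant under $x\mapsto1/x$, continues to $\Im u=-\pi/2$. It is the identity at $u=-\eta$. For real $v$, the operators at $v-\eta$ and $-v-\eta$ are inverse to each other ([22, Theorem 4.1] and [2]). They are also adjoint, hence unitary. For $\Im u=\pi/2$ one has $|W_u|=1$.

At $\theta=\xi_1-\eta$ the identity operator opens the ring, and $T$ becomes an ordered product of such unitary factors. Thus $|Q(\xi_1-\eta)|=1$. As $\varphi(\xi_1)=0$, we get $X=1$.

Now $|Q^\pm|^2=1+Y$ on $\mathbb R$, so $Q$ has no pole on the boundary of the strip. Equation (2.3) then gives holomorphy for $|\Im\theta|\le\pi$. ∎

We shall often use the following consequence: a zero $\zeta$ in the strip forces $Y(\zeta\pm\eta)=-1$, with the sign for which $\zeta\pm\eta$ stays in the strip.

### 2.3 The ground state

Let $\mathsf k(\theta)=1/(2\pi\cosh\theta)$. The Poisson–Jensen formula reads
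$$\log|Q(\theta)|=\Re\int_{\mathbb R}\mathsf k(\theta-u)\log(1+Y(u))\,du+\sum_{\zeta}\log\Big|\tanh\frac{\theta-\zeta}2\Big| ,\tag{2.5}$$
where $\zeta$ runs over the zeros inside the strip.

For the *homogeneous* chain $\xi=0$, the kernel of $T(0)T(0)^*$ is positive, so its top eigenvalue is simple. Let $Q^0=Q^0_N$ be the corresponding function, with $Q^0(0)>0$.

**Proposition 2.3.**

1. *$|Q^0|\ge1$ in the strip. No other eigenvalue of the homogeneous chain is free of zeros there.*
2. *If at least $2N$ rapidities of a chain vanish, its eigenvalues satisfy $|Q|\le|Q^0_N|$ in the strip.*
3. *For large $K$ and all $N$, $\log Q^0\le3K$ on $\mathbb R$, and $\log Q^0\le CK^2/N$ on $[-1,1]$.*

*Proof.* If $Q^0$ has no zero inside the strip, then $Y\ge0$ on $\mathbb R$, and (2.4) gives $|Q^0|\ge1$. So the set of $\varepsilon$ for which this happens is closed. It is also open, since a zero approaching the boundary would force $Y=-1$ at a real point.

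It contains all large $\varepsilon$. Indeed, $W_u\to1$, $Q^0\to1$ and $\varphi\to0$ uniformly in the region of imaginary parts at most $\pi/3$, and a zero with larger imaginary part would force $Y=-1$ in that region. Hence $|Q^0|\ge1$ for every $\varepsilon$.

Define, on $K$-periodic functions,
$$\mathcal Nu=\mathsf k*\log\big(1+\sigma^{2N}e^{u(\cdot+\delta)+u(\cdot-\delta)}\big).$$
This map is monotone, and $\mathcal N(u+a)<\mathcal Nu+a$ for $a>0$. Looking at the maximum of $u-\bar u$ shows that $u\le\mathcal Nu$ and $\bar u\ge\mathcal N\bar u$ imply $u\le\bar u$.

By (2.5), $\log|Q|\le\mathcal N\log|Q|$, with equality for a zero-free eigenvalue of the homogeneous chain. This proves 1, and 2 on $\mathbb R$. Equation (2.4) and the maximum principle extend 2 to the strip.

For 3, let $J=[-1,1]+K\mathbb Z$ and solve
$$v=\mathsf k*\big(v(\cdot+\delta)+v(\cdot-\delta)+2/K-\mathbf 1_J\big)$$
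with mean zero. The $j$-th Fourier coefficient of $v$ is at most $K^{-1}(\cosh(\pi^2j/K)-1)^{-1}$ in modulus, so $|v|\le K$. For $a\ge2K$ one has $\log(1+\sigma^{2N}e^a)\le a+2/K-\mathbf 1_J$. Hence $\bar u=2K+v$ satisfies $\bar u\ge\mathcal N\bar u$. The last bound follows from (2.5) and $\sigma^{2N}(u)\le\exp(-4Ne^{-|u|})$. ∎

For $N\to\infty$ with $\delta$ and $\mathsf r=8Ne^{-K/2}$ fixed, $\varphi(K/2+\theta)$ tends to $e^{-\mathsf r\cosh\theta}$. The equation $u=\mathcal Nu$ then becomes the staircase equation of [24], with resonance parameter $\delta$.

## 3 The low-lying eigenvalues

### 3.1 The scaling regime

Fix $m\ge3$ and $\alpha>1$ such that
$$2\pi/\gamma-2\alpha=m-3+\beta,\qquad0<\beta<1 .\tag{3.1}$$
Let $\varepsilon\to0$ and $\log N/\delta\to\alpha$ along a sequence. We pass to subsequences freely. Statements proved for all such sequences hold uniformly.

A line has *type* $x$ if its rapidity is $(\alpha+x+o(1))\delta$. From now on, all rapidities of a chain vanish except for a fixed number of *defects*. Their types lie in $(0,2)$, and modulo 1 they are distinct and differ from $0$ and $\beta$. A defect is *simple* if its type is less than 1.

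A sequence of eigenvalues is *low-lying* if $Q(\theta_*)\ge e^{-C/N}$ for some $\theta_*\in[-\frac12,\frac12]$. This also fixes the sign of $Q$.

**Lemma 3.1.** *All eigenvalues are uniformly bounded in the strip. If $Q$ is low-lying, there are bounded real numbers $E,\bar E$ and a constant $L$ such that, in the part $|\Re\theta|\le\log N-L$ of the strip,*
$$\log Q(\theta)=-\frac\pi N\big(Ee^\theta+\bar Ee^{-\theta}\big)+O\big(N^{-3}e^{3|\Re\theta|}\big).\tag{3.2}$$
*Moreover $t$ is bounded for $0\le\Im\theta\le\pi/2$, and $Q$ is bounded for $|\Im\theta|\le\pi$.*

*Proof.*

**• Boundedness.** It suffices to bound $U=\log(1+Y)$ for $Q^0$. By Proposition 2.3, $U\le\log2$ on the set $\operatorname{dist}(\theta,K\mathbb Z)\le\log N-\sqrt\delta$, whose components are longer than $3\delta/2$. Everywhere,
$$U\le\log2+(\mathsf k*U)(\cdot+\delta)+(\mathsf k*U)(\cdot-\delta).$$
The last two terms average $U$ over a random step $\pm\delta+O(1)$. Within $m+1$ steps this walk reaches the above set with probability at least some $c_0>0$. So $\sup U\le C+(1-c_0)\sup U$.

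**• The expansion.** The positive part of (2.5) at $\theta_*$ is $O(1/N)$. For low-lying $Q$ this gives
$$\int e^{-|u|}|\log(1+Y)|\,du+\sum_\zeta e^{-|\Re\zeta|}\cos\Im\zeta\le C/N .$$
A zero with $|\Re\zeta|\le\log N-L+1$ therefore lies within $O(e^{-L})$ of the boundary. It would force $Y=-1$ near the real axis, where $|Y|\le C\exp(-e^{L})$. So there is no such zero when $L$ is large.

Expanding the kernels in (2.5) gives (3.2), with
$$E=\frac{2N}\pi\sum_{\Re\zeta>0}e^{-\zeta}-\frac N{\pi^2}\int_0^\infty e^{-u}\log(1+Y)\,du$$
and the mirror formula for $\bar E$. Near the boundary of the strip one shifts the contour, which is allowed because $Y$ is holomorphic and small there.

**• The bound on $t$.** By (2.3) and (3.2), $t$ is bounded on the real set $F=\{\operatorname{dist}(\theta,K\mathbb Z)\le\log N-L\}$. Suppose that its supremum $\Lambda$ over the half-strip $0\le\Im\theta\le\pi/2$ tends to infinity. Since $|t^+|=|t(\cdot+\delta)|$ on $\mathbb R$, the supremum is attained at a real point $\theta_0\notin F$.

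Let $j$ be the first index with $\theta_0-j\delta\in F$; it is bounded. Put $f_i=t(\theta_0-i\delta+\cdot)/\Lambda$. Then $f_j\to0$ on a real interval, hence inside the half-strip.

For $i<j$, (2.3) reads $f_{i+1}^+=\varphi^+(\theta_0-i\delta+\cdot)f_i$, and the coefficient is bounded above and below on the unit disc. So $f_i$ is bounded on that disc. If $f_{i+1}\to0$ inside the half-strip, then $f_i\to0$ on the lower half of the disc, hence on all of it, and hence inside the half-strip. Descending induction gives $f_0(0)\to0$, which is absurd. The last bound on $Q$ now follows from (2.3). ∎

### 3.2 The Kac labels

The *window* $(\log4N,\,K-\log4N)$ has length $(m-3+\beta+o(1))\delta$. Its two ends are the *first* and *second edge*.

Take a real point $b$ of type $x\in(0,1)$, and let $n=h-3$ be the number of points $b,b+\delta,\dots$ in the window. Then $h=m+1$ on *arc I*, $0<x<\beta$, and $h=m$ on *arc II*, $\beta<x<1$. Modulo $\delta$, each arc joins the two edges. The defects cut the arcs into sub-arcs.

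For low-lying $Q$, let $Q_j$, $t_j$ and $\varphi_j$ be the limits of $Q$, $t$ and $\varphi$ at $b+(j-1)\delta+\theta$. Then $Q_0=1$, $Q_{n+1}=\varpi$, and for $1\le j\le n$
$$Q_j^+Q_j^-=1+\varphi_jQ_{j-1}Q_{j+1},\qquad t_jQ_j=Q_{j+1}^++\varphi_j^-Q_{j-1}^-,\qquad t_{j-1}^+=\varphi_j^+t_j .\tag{3.3}$$
We use three kinds of base point. In each, $\varphi_j=\pm1$ for $j\ge2$, and $\varsigma$ denotes a sign:

- if the distance from $b$ to the ends of its sub-arc tends to infinity, $\varphi_1=\varsigma$;
- if $b$ is a simple defect, $\varphi_1=\varsigma\tanh(\theta/2)$;
- if $b=\log4N$, then $n=m-2$ and $\varphi_1=\varsigma\exp(-e^{-\theta})$.

When all defects are simple, $\varphi_j=1$ for $j\ge2$, and $\varsigma$ is $-1$ to the number of defects of larger type.

Now apply (2.3) at the two points just outside the window. At $j=0$, $\varphi^-\to0$ slightly above the real axis, so $t_0=Q_1^+$. At $j=n+1$, $\varphi^+\to0$ slightly below it, so $t_n^+=\varpi Q_n^-$. Hence, for $n\ge1$, the function $G=Q_1/\varphi_1^-$ continues to the band $0\le\Im\theta\le h\pi/2$ by
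$$G(\theta+(j+1)\eta)=\pm t_j(\theta)\quad(1\le j\le n),\qquad G(\theta+h\eta)=\pm Q_n(\theta).\tag{3.4}$$
It is holomorphic and bounded in the part $\Im\theta\ge\pi$ of the band, and real on its upper side.

Write $[j]_s=\sin(\pi js/h)/\sin(\pi s/h)$.

**Lemma 3.2.**

1. *Each sub-arc carries a label $s\in\{1,\dots,h-1\}$ such that $Q_j=\pm[j+1]_s$ there. If all defects are simple, $Q_j=\varsigma[j+1]_s$ for $1\le j\le n+1$.*
2. *If all defects are simple, the labels on the two sides of a defect differ by one.*
3. *At an edge, no $Q_j$ vanishes identically.*

*Proof.* For $h=3$, the equation $\varpi=\varsigma[2]_s$ defines $s$, and 2 holds because $\varsigma$ changes sign at a defect. So let $n\ge1$.

1. Here $G$ is bounded in the band and real on both sides. By reflection it is constant. The second relation of (3.3) is then the Chebyshev recursion, up to signs, and the relation $t_n=\varpi Q_n$ says that its term of degree $n+2$ vanishes. So $G=2\cos(\pi s/h)$. These values form a finite set, so by continuity $s$ is constant along the sub-arc.

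2. Now $G$ has at most one pole in the band, a simple one at $\eta$. Its limits at $-\infty$ and $+\infty$ are $a=2\cos(\pi s/h)$ and $a'=2\cos(\pi s'/h)$, where $s,s'$ are the two labels.

The function $P=G^+G^-=1+\varphi_1Q_2$ has at most a simple pole at $i\pi$, and no other pole in the band. It is non-negative on both sides of the band. By reflection it is rational in $\lambda=e^{2\theta/h}$:
$$P=\frac{a^2\lambda^{-1}+a'^2\lambda-d}{\lambda+\lambda^{-1}-2\cos(2\pi/h)} .$$
If $aa'>0$, then $Q_1$ changes sign on $\mathbb R$. If $aa'<0$, then $G$ changes sign on the upper side. In both cases $P$ vanishes at $\lambda_*e^{\pm i\pi/h}$, for a real $\lambda_*$ with the sign of $aa'$. This gives $d=2aa'\cos(\pi/h)$. If $aa'=0$, the positivity of $P$ for real $\lambda$ gives $d=0$, so the same formula holds.

Since $P=1$ at $\theta=0$,
$$a^2+a'^2-2aa'\cos(\pi/h)=4\sin^2(\pi/h),\tag{3.5}$$
which means $s'=s\pm1$.

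3. By (3.2), $Q_1\not\equiv0$, so by (3.4), $Q_n\not\equiv0$. Suppose $Q_j\equiv0$ with $1<j<n$. Then $Q_{j-1}Q_{j+1}=\pm1$, so $Q_{j+1}$ is bounded above and below in the strip. It is unimodular on the boundary, hence equal to $\pm1$.

Then $t_{j+1}=\pm Q_{j+2}^+$, so $G$ is real on the line $\Im\theta=(j+1)\pi/2$. By reflection $G$ is constant. But then $Q_1=\pm G\exp(-ie^{-\theta})$ is not real. The second edge is treated through $Q(-\theta)$, which is an eigenvalue of the chain $-\xi$. ∎

We write $s$ for labels on arc I and $r$ for labels on arc II. With simple defects, a low-lying eigenvalue thus defines two paths, running from labels $(r,s)$ at the first edge to labels $(r',s')$ at the second. On every sub-arc $\varpi=\varsigma(-1)^{\text{label}+1}$. So, for an even number of defects, $r+s$ and $r'+s'$ are even.

### 3.3 The conformal weights

Let $\Delta_{r,s}$ be the Kac weights of $\mathcal M_m$ (Appendix B). We keep the letters $E,\bar E$ for the limits of these numbers.

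**Proposition 3.3.** *Let the chain have an even number of defects, all simple. Then*
$$E\in\Delta_{r,s}-c/24+\mathbb Z,\qquad E\ge-c/24,$$
*and $E=-c/24$ only if $(r,s)=(1,1)$. The same holds for $\bar E$ and $(r',s')$. For the homogeneous chain, $E=\bar E=-c/24$ holds for exactly one eigenvalue, namely $Q^0$.*

*Proof.* At the first edge, $\varphi_1=\exp(-e^{-\theta})$. We have $Q_j\to[j+1]_s$ at $+\infty$ and $Q_j\to[j]_r$ at $-\infty$. By (3.2),
$$\log Q_1=-4\pi Ee^\theta+O(e^{3\Re\theta})\qquad(\Re\theta\to-\infty).\tag{3.6}$$
At the second edge the functions $\varpi Q_{n+1-j}(-\theta)$ have the same properties, with $\bar E,r',s'$, once the sign $\varsigma$ is absorbed in the boundary value. So we treat the first edge.

Put $c_j=(-1)^{j(j-1)/2}$, $y_0=\exp(-e^{-\theta})$ and $y_j=c_jQ_j$ for $j\ge1$. Then
$$y_j^+y_j^-+y_{j-1}y_{j+1}=1\quad(1\le j\le n),\qquad y_{n+1}=\pm1 .\tag{3.7}$$
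By Lemma 3.2, this continues $y_1,\dots,y_n$ meromorphically. Being bounded for $|\Im\theta|<\pi$, they have no poles for $|\Im\theta|\le\pi$.

**• A conserved quantity.** Below, $\equiv$ means equality modulo $4\pi^2\mathbb Z$. On the curve $e^u+e^v=1$ define
$$\mathcal L(u,v)=-\mathrm{Li}_2(e^v)+\big(u-\mathrm{Log}(1-e^v)\big)v .$$
This is well defined modulo $4\pi^2$, and
$$d\mathcal L=u\,dv,\qquad \mathcal L(u+2\pi i,v)\equiv\mathcal L+2\pi iv,\qquad\mathcal L(u,v+2\pi i)\equiv\mathcal L .$$

For $x$ near $\mathbb R$, take a nearly vertical path from $x-\eta$ to $x$, followed by its translate by $\eta$, avoiding all zeros. Choose continuous logarithms $\ell_j$ of $y_j$ along it, with $\ell_0=-e^{-\theta}$. Set
$$I_{jk}=\ell_j(\ell_k^++\ell_k^-)+\int_{x-\eta}^x\ell_j^+\,d\ell_k-\int_x^{x+\eta}\ell_j^-\,d\ell_k=I_{kj},$$
$$\mathcal A(x)=\sum_{j=1}^n\mathcal L(\ell_j^++\ell_j^-,\ \ell_{j-1}+\ell_{j+1})-\sum_{j=0}^{n-1}I_{j,j+1}.$$
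Adding $2\pi i$ to $\ell_j$ changes both sums by $4\pi i(\ell_{j-1}+\ell_{j+1})$, modulo $4\pi^2$. Moving the path across a zero $\zeta$ of $y_j$ changes $\mathcal A$ by an integer multiple of $2\pi i(\ell_{j-1}+\ell_{j+1})(\zeta\pm\eta)$. This is $\equiv0$, because $y_{j-1}y_{j+1}=1$ at that point.

Finally, $dI_{jk}=(\ell_j^++\ell_j^-)d\ell_k+(\ell_k^++\ell_k^-)d\ell_j$ and $\ell_0^++\ell_0^-=0$. So $d\mathcal A=0$, and $\mathcal A$ is constant modulo $4\pi^2$.

**• Its limits.** When $y_j$ and $y_k$ tend to non-zero constants, $I_{jk}\to2\ell_j\ell_k$. Suppose instead that $y_j\to0$ for some $j\ge1$. Its neighbours then tend to $\pm1$. Take $\ell_j(x)$ principal and $v=\ell_{j-1}+\ell_{j+1}=\mathrm{Log}(1-y_j^+y_j^-)$.

After integration by parts, the $j$-th term $\mathcal L$ minus the integrals in $I_{j,j\pm1}$ equals
$$-\mathrm{Li}_2(e^v)-v\,\mathrm{Log}(1-e^v)+\ell_j(v^++v^-)+\int_{x-\eta}^xv\,d\ell_j^+-\int_x^{x+\eta}v\,d\ell_j^- .$$
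This tends to $-\pi^2/6$, since $v$ is divisible by $y_j^+y_j^-$ and $y_j,y_j'\to0$. The remaining terms $\ell_j(\ell_k^++\ell_k^-)$ cancel, up to $o(1)$, against the $k$-th term $\mathcal L$, because $\mathcal L(u,v)=uv+O(ve^v)$ as $e^v\to0$.

So the limit depends only on the limiting constants. Call it $\mathcal A_h(s)$ when these are $c_j[j+1]_s$. Then $\mathcal A(+\infty)\equiv\mathcal A_{m+1}(s)$.

At $-\infty$ we have $y_{j+1}\to c_j[j+1]_{m-r}$. The first term $\mathcal L$ tends to 0, and (3.6) gives $I_{01}\to4\pi^2E$. Hence
$$4\pi^2E\equiv\mathcal A_m(m-r)-\mathcal A_{m+1}(s).\tag{3.8}$$

**• The value of $\mathcal A_h(s)$.** Put $\phi=\pi s/h$. The constants $y_j=c_j\sin(a+j\phi)/\sin\phi$ solve the first relation of (3.7) for all $j\in\mathbb Z$, and $y_{j+h}=\pm y_j$. Hence
$$\mathcal B=\sum_{j=0}^{h-1}\mathcal L(2\ell_j,\ell_{j-1}+\ell_{j+1})-2\sum_{j=0}^{h-2}\ell_j\ell_{j+1}-2\ell_0\ell_{h-1}$$
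is independent of $a$ and of the branches, modulo $4\pi^2$.

As $a\to\phi$, we have $y_0\to1$ and $y_{-1},y_{h-1}\to0$. The previous step gives $\mathcal B\equiv\mathcal A_h(s)-\pi^2/6$.

As $a\to+i\infty$, we may take $\ell_{j+1}-\ell_j\to i(\pi j-\phi)$. The inversion formula for $\mathrm{Li}_2$ turns the $j$-th term $\mathcal L$ into $\pi^2/6+2\ell_j^2+o(1)$. So
$$\mathcal B\equiv\frac{h\pi^2}{6}+\sum_{j=0}^{h-2}(\ell_{j+1}-\ell_j)^2+(\ell_{h-1}-\ell_0)^2+o(1).$$
Comparing the two limits,
$$\frac{\mathcal A_h(s)}{\pi^2}=\frac{h+1}6+\frac{s^2}h-\sum_{j=0}^{h-2}j^2-\Big(\frac{(h-1)(h-2)}2-s\Big)^2\pmod4 .$$
Insert this in (3.8). With $p=m(m-1)/2$, the integer terms add up to
$$(p-s)^2-(p+r+1-2m)^2+(m-1)^2+m-2r,$$
which is divisible by 4 because $r+s$ is even. Therefore, modulo $\mathbb Z$,
$$E=\frac{r^2}{4m}-\frac{s^2}{4(m+1)}-\frac1{24}=\Delta_{r,s}-\frac c{24}.$$

**• The lower bound.** The edge limits $Q_j^0$ of the ground state are at least 1 on $\mathbb R$, so its labels are $(1,1)$. The numbers $M_j=\sup_{\mathbb R}Q^0_j$ obey $M_j^2\le1+M_{j-1}M_{j+1}$. Looking at the maximum of $M_j/(j+1)$ gives $M_j\le j+1$. Hence
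$$E^0=-\frac1{4\pi^2}\int e^{-u}\log(1+\varphi_1Q_2^0)\,du\in\Big[-\frac3{4\pi^2},0\Big],$$
and the congruence forces $E^0=-c/24$.

By Proposition 2.3, $\log|Q_1^0/Q_1|$ is non-negative and superharmonic in the strip. On $\mathbb R$ it equals $4\pi(E-E^0)e^\theta+O(e^{3\theta})$ at $-\infty$. So $E\ge E^0$. If $E=E^0$, Hopf's lemma gives $Q_1=Q_1^0$. Then (3.3) gives $Q_j=Q_j^0$ for all $j$, so the labels are $(1,1)$.

If this happens at both edges of the homogeneous chain, no local limit of $Q$ has a zero in the strip. So $Q$ has none for small $\varepsilon$, and $Q=Q^0$ by Proposition 2.3. ∎

## 4 The multiplicities and modular covariance

### 4.1 A uniform bound

**Proposition 4.1.** *If $\theta\in[-\frac12,\frac12]$ and $M/N$ is bounded above and below, then $\sum_QQ(\theta)^{2M}\le C$.*

*Proof.* By (2.2), defects can be turned into horizontal lines, where they contribute bounded factors. So we may take the chain homogeneous. Write the sum as $Z(N,M)=Z(M,N)$, and put $\lambda_N=Q_N^0(\theta)^2$. Then
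$$Z(N,M')\le\lambda_N^{M'-M}Z(N,M)\qquad(M'\ge M).\tag{4.1}$$

**• A crude bound.** The series of Appendix B give $Z(1,1)\le e^{CK^2}$. By Proposition 2.3 and (4.1), doubling the size costs a factor at most $e^{CK^2}$. Hence $\log Z(N,N)\le CK^3$.

**• A contraction.** By Lemma 3.2 there are real points $\theta_1,\dots,\theta_m$ and $\theta'_1,\dots,\theta'_{m-1}$, with $\theta_1=\theta_1'=\theta$, such that $Q(\theta_j)\to[j]_s$ and $Q(\theta'_i)\to[i]_r$ for low-lying $Q$. Put
$$\Pi(Q)=\sum_{i,j}\frac{\sin(\pi i/m)}{\sin(\pi/m)}\,\frac{\sin(\pi j/(m+1))}{\sin(\pi/(m+1))}\,Q(\theta'_i)Q(\theta_j).$$
This is bounded. For low-lying $Q$ it tends to 0 unless $(r,s)=(1,1)$.

By (2.2), each sum $\sum_QQ(\theta_i')Q(\theta_j)Q(\theta)^{2M}$ is a sum of even powers for another chain, so it is non-negative. Keeping only $i=j=1$,
$$Z(N,M+1)\le\sum_Q\Pi(Q)Q(\theta)^{2M}.$$
By Proposition 3.3, $\lambda_N\le e^{1/N}$. Also $Q^0$ is the only eigenvalue with labels $(1,1)$ and $Q(\theta)^2\ge e^{-3/N}$, because $2\pi(e^{-1/2}-\frac1{12}\cosh\frac12)>3$. The other eigenvalues above this threshold contribute $o(1)Z(N,M+1)$, which is absorbed on the left. Those below it contribute at most $Ce^{-3(M-N)/N}Z(N,N)$ when $M\ge N$.

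Applying (4.1) once more, for any two sizes $M\ge N$ in the scaling regime,
$$Z(M+1,M+1)\le Ce^{M/N}+Ce^{-3M/N}Z(N,N).$$

**• Iteration.** If $Z(N,N)\le B$ with $B\ge e^4$, take $M=\lceil\frac14N\log B\rceil$. The new bound is $C'B^{1/4}$. Start from the size $\lceil Ne^{-\sqrt\delta}\rceil$ and the crude bound. After $O(\log K)$ steps the bound is a constant, while the size has grown only by $e^{O(\log^2K)}$.

Further steps multiply the size by bounded factors. So we reach some $N'\le\min(N,M)$, comparable to $N$, with $Z(N',N')\le C$. Now (4.1) concludes. ∎

Applied with $M/2$ in place of $M$, this shows that the eigenvalues with $|Q(\theta)|\le e^{-\Lambda/N}$ contribute $O(e^{-c_0\Lambda})$, with $c_0>0$. The number of the others is bounded for each $\Lambda$.

### 4.2 The algebra of defect lines

Take $2N$ vertical and $2M$ horizontal lines, with $M/N\to y$. An even number of each kind have distinct types in $(0,1)\setminus\{\beta\}$. The remaining vertical lines are at $0$, and the remaining horizontal ones at $\theta\in[-\frac12,\frac12]$.

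Read each arc from the first edge to the second, writing $V$ for a vertical line and $H$ for a horizontal one. This gives a monomial $w$ in the algebra $\mathbb C\langle V,H\rangle\otimes\mathbb C\langle V,H\rangle$, with one factor for each arc. Put
$$\tau=iye^\theta,\qquad\tau'=iye^{-\theta},\qquad q=e^{2\pi i\tau},\qquad q'=e^{2\pi i\tau'} .$$
By Section 3 and Proposition 4.1, along a subsequence $Z$ tends to
$$\pm\sum_{\text{paths}}\sum_{E,\bar E}\mathsf n(\text{paths};E,\bar E)\,q^Eq'^{\bar E}\prod_H2\cos(\pi s_H/h).\tag{4.2}$$
Here the integers $\mathsf n\ge0$ count eigenvalues, and $s_H$ is the label of the sub-arc containing $H$. The sign is $-1$ to the number of pairs $(V,H)$ in which $V$ has the larger type. It is unchanged under $V\leftrightarrow H$, since the number of all pairs is even.

The limit does not change if a horizontal line moves within its sub-arc, or if two horizontal lines are added at $\theta$. By (2.2), the same is true of vertical lines. The integers $\mathsf n$ can be recovered from these limits by interpolation and Laplace inversion. So each of them is independent of the positions of the defects, and for small $\varepsilon$ it is the same for $N$ and $N+1$. It is therefore the same for all sizes comparable to $N$. We fix a subsequence along which all these integers stabilise.

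The paths that occur have even total length, and $r+s$ is even at both ends. Extend $\mathsf n$ by invariance under the flip $(r,s)\mapsto(m-r,m+1-s)$ of all labels, and by zero to paths of odd total length.

Let $\langle w\rangle$ be the series (4.2), without the sign, summed over all paths. It vanishes unless $w$ has even degree in both $V$ and $H$, and in that case it is twice the original series. As $y$ is arbitrary, it converges for all $\tau,\tau'$ in the upper half-plane. If $w^*$ is obtained by $V\leftrightarrow H$, then (2.2) and analytic continuation give
$$\langle w^*\rangle(-1/\tau,-1/\tau')=\langle w\rangle(\tau,\tau').\tag{4.3}$$

Exactly one arc has even $h$. Call a pair of paths *exceptional* if, on that arc, the path has length zero and sits at the midpoint $h/2$.

**Lemma 4.2.** *For non-exceptional paths, $\mathsf n$ depends only on the end points and on $E,\bar E$.*

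*Proof.* We work on one arc, modulo the largest two-sided ideal on which $\langle\cdot\rangle$ vanishes. By (3.5),
$$H^2V-2\cos(\pi/h)HVH+VH^2=4\sin^2(\pi/h)V .$$
By (4.3), the same relation holds with $H$ and $V$ exchanged. (These relations are familiar from the skein algebra of the torus [4].)

Let $P_s$ be the polynomial in $H$ that selects the label $s$. The elements $\mathsf u_s=P_sVP_{s+1}VP_s$ and $\mathsf d_s=P_sVP_{s-1}VP_s$ insert an excursion up or down. Multiplying the exchanged relation by $P_s$ on both sides gives
$$\sin\frac{\pi(s+1)}h\,(\mathsf u_s-P_s)=\sin\frac{\pi(s-1)}h\,(\mathsf d_s-P_s).$$
Thus $\mathsf u_1=P_1$. Let $2\le s<h/2$, and assume $\mathsf u_{s-1}=P_{s-1}$. Then $\mathsf d_s^2=\mathsf d_s$, so
$$\mathsf u_s^k(P_s-\mathsf d_s)=\lambda^k(P_s-\mathsf d_s)$$
for some $0<\lambda<1$. Inserted in any path, the left side gives integer coefficients for every $k$. Hence $\mathsf d_s=P_s=\mathsf u_s$. The case $s>h/2$ is symmetric.

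For $s=h/2$ we get $\mathsf u_s=\mathsf d_s$. In a path of positive length, one of these two is also an excursion from a neighbour of $s$, so it can be removed. All non-exceptional paths with given ends are related by these moves. ∎

Let $\mathcal Z_{ab}=\sum\mathsf n\,q^Eq'^{\bar E}$ be the series of a non-exceptional pair of paths from $a=(r,s)$ to $b=(r',s')$. For an exceptional pair, with ends $i,i'$ on the other arc, write the series as $\mathcal Z_{ab}+R_{ii'}$. Then
$$\langle w\rangle=\sum_{a,b}\Phi(w)_{ab}\mathcal Z_{ab}+\sum_{i,i'}\Phi'(w)_{ii'}R_{ii'} .\tag{4.4}$$
In the representation $\Phi$, on each arc, $H$ is diagonal with entries $2\cos(\pi s/h)$ and $V$ is the adjacency matrix of the labels. The representation $\Phi'$ is the same on the arc with odd $h$, and has $H=V=0$ on the other arc.

These representations are irreducible and inequivalent, so their matrix entries can be prescribed independently. The orthogonal matrices $\big(\sqrt{2/h}\,\sin(\pi jk/h)\big)_{jk}$ exchange $H$ and $V$. So (4.3) conjugates $\mathcal Z$ and $R$, separately, by these matrices.

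Restrict $\mathcal Z$ to labels with $r+s$ even. Using flip invariance and Proposition 3.3, we find
$$\mathcal Z(-1/\tau,-1/\tau')=\mathsf S\mathcal Z\mathsf S,\qquad\mathcal Z(\tau+1,\tau')=\mathsf T\mathcal Z,\qquad\mathcal Z(\tau,\tau'+1)=\mathcal Z\mathsf T,$$
where $\mathsf S,\mathsf T$ are the modular matrices of $\mathcal M_m$.

Conjugating the second law by the first gives $\mathcal Z(\frac\tau{1-\tau},\tau')=\mathsf{STS}\,\mathcal Z$. Since $\mathsf{TSTST}=\mathsf S$,
$$\mathcal Z(-1/\tau,\tau')=\mathsf S\,\mathcal Z(\tau,\tau'),\tag{4.5}$$
and likewise in $\tau'$. In the same way, $R$ transforms in $\tau$ alone by unitary matrices under the whole modular group.

### 4.3 The characters

We use the notation of Appendix B.2.

**Lemma 4.3.** *Let $f=(f_a)$ be holomorphic and transform like $\chi$. Assume that its Fourier coefficients are non-negative, that its exponents are at least $-c/24$, and that $-c/24$ occurs only in $f_{(1,1)}$. Then $f$ is a linear combination of $\chi$ and $\chi^{\mathsf D}$. The second term is needed only if $4\mid\nu$ and $\mathsf D$ moves the label $(2,2)$.*

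*Proof.* Expand the associated form $F$ in the $\vartheta^{(d)}$. Subtract a multiple of $\chi$ to remove the exponent $-c/24$, and allow also the subtraction of a multiple of $\chi^{\mathsf D}-\chi$. If something remains, let $g\ge2$ be the least value of $\gcd(d,\nu/d)$ occurring in the remainder.

Let $v(k)$ be the coefficient of $q^{g^2/4\nu}$ in the $k$-th component of the remainder. Then $v$ is non-zero, even, and constant on cosets of $(2\nu/g)\mathbb Z$. It satisfies $v(\iota k)=-v(k)$, and vanishes where $\operatorname{sg}(k)=0$.

The subtracted terms contain this exponent only for $k$ in a set $\mathcal K$. It is $\{\pm g,\pm\iota g\}$, together with its translate by $\nu$ if $g$ is even. Since $g^2/4\nu<1$, for $k\notin\mathcal K$ the number $\operatorname{sg}(k)v(k)$ is a Fourier coefficient of $f$. So it is non-negative.

Take a coset on which $v\ne0$; it has $g$ elements. Write $g=g_1g_2$ with $g_1^2\mid m$ and $g_2^2\mid m+1$. On the coset, the angles $\pi k/m$ and $\pi k/(m+1)$ run independently through $g_1$ and $g_2$ equally spaced values. Hence each sign of $\operatorname{sg}(k)$ occurs at least $\lfloor g/2\rfloor$ times.

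So the coset meets $\mathcal K$, and by symmetry we may assume that it contains $g$. It contains neither $-g$, because $\nu\neq g^2$, nor $\pm\iota g$, because $v$ has the opposite sign there. Thus it meets $\mathcal K$ only in $g$ and, for even $g$, in $g+\nu$. These have $\operatorname{sg}=+1$ and $-1$ respectively. This forces $g\le3$.

If $g=3$, one of $m,m+1$ is a multiple $h$ of 9. The signs on the coset are those of $\sin(3\pi/h+2\pi j/3)$ for $j=0,1,2$. For $h=9$ one of them vanishes, which is excluded. Otherwise they are $+,+,-$. So both signs occur outside $\mathcal K$, which is also excluded.

If $g=2$, then $4\mid\nu$, and $v$ is determined by $v(2)=v(2+\nu)\ne0$. So $\mathsf D$ moves the class of 2, and a multiple of $\chi^{\mathsf D}-\chi$ removes $v$. After this subtraction, the argument shows that nothing remains. ∎

**Proposition 4.4.** *One has $R=0$, and $\sum_a\mathcal Z_{aa}=\sum_a\chi_a(\tau)\chi_a(\tau')$, with sums over labels with $r+s$ even.*

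*Proof.*

**• The matrix $\mathcal Z$.** By (4.5) and Proposition 3.3, Lemma 4.3 applies to the Fourier coefficients of each row and each column of $\mathcal Z$. So
$$\mathcal Z_{ab}=\sum_{i,j\in\{0,1\}}m_{ij}\,\chi_{\mathsf D^ia}(\tau)\chi_{\mathsf D^jb}(\tau'),$$
where only $m_{00}$ is present unless $\mathsf D$ moves $(2,2)$. In that case the $m_{ij}$ are the coefficients of $(qq')^{\Delta_{2,2}-c/24}$ in four entries of $\mathcal Z$, so they are non-negative integers. Uniqueness of the ground state gives $\sum m_{ij}=1$. Hence exactly one term occurs.

For the homogeneous chain, $Q(\theta)\mapsto Q(-\theta)$ permutes the eigenvalues, preserves the labels, and exchanges $E$ and $\bar E$. So $\mathcal Z_{aa}$ is symmetric in $\tau,\tau'$ for $a=(2,2)$. This excludes $m_{01}$ and $m_{10}$. Either remaining term gives the stated sum.

**• The exceptional part.** A label containing the midpoint has $|(m+1)r-ms|\ge h/2$, so $\Delta_{r,s}>c/24$. Also $\mathsf D$ preserves the set of such labels. For such $a$, all exponents $E$ in $\mathcal Z_{ab}$ are therefore positive. So the coefficients of $R$ with $E\le0$ count eigenvalues, and are non-negative. We now show that they are also non-positive.

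Take a chain with one defect of type $x+1$, where $x$ is on the arc with even $h$. Add an even number $k$ of simple defects on the other arc. Insert horizontal lines next to the first edge, so as to form the even polynomial $P_{h/2}(H)$ on the former arc. On the other arc, whose value of $h$ we call $h'$, form the even polynomial $P=P_i+P_{h'-i}$ in the same way.

By Lemma 3.2, every low-lying eigenvalue receives a non-negative weight in the limit. So the limit of this combination of partition functions is the Laplace transform of a positive measure in $(E,\bar E)$.

Now apply (2.2) to each monomial. The defect of type $x+1$ becomes a horizontal line, which contributes $[3]_s=H^2-1$. By (4.3), the limit is half of
$$\big\langle P_{h/2}(H)(V^2-1)\otimes P(H)V^k\big\rangle .$$
By (4.4), the part of this series with $E\le0$ is the corresponding part of
$$-\sum_{j,j'}\big(P(H)V^k\big)_{jj'}R_{jj'} .$$
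The matrix entries here are non-negative. As $i$ and $k$ vary, they reach every pair $j,j'$ of equal parity, and $R_{jj'}=0$ for the other pairs. So $R$ has no terms with $E\le0$.

For fixed $i'$ and $\tau'$, the function $\sum_i|R_{ii'}|^2$ of $\tau$ is thus subharmonic, modular invariant, and tends to 0 at the cusp. It vanishes by the maximum principle. ∎

## 5 The staircase of minimal models

**Theorem 5.1.** *Fix $\gamma\in(0,\pi)$ with $\gamma/\pi$ irrational, an integer $m\ge3$, and $\alpha>1$ such that*
$$m-3<2\pi/\gamma-2\alpha<m-2 .$$
*Let $\varepsilon\to0$, $\log N/\delta\to\alpha$ and $M/N\to y\in(0,\infty)$.*

1. *For $|\Im\theta|<\pi/2$, the partition function of the homogeneous model satisfies*
$$Z(0,\dots,0;\theta,\dots,\theta)\longrightarrow\frac12\sum_{r=1}^{m-1}\sum_{s=1}^m\chi_{r,s}(iye^\theta)\,\chi_{r,s}(iye^{-\theta}).$$
*For imaginary $\theta$ the weights are positive, and the limit is the diagonal modular invariant of $\mathcal M_m$ at $\tau=iye^\theta$.*

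2. *The low-lying eigenvalues satisfy $\log Q(\theta)=-\frac\pi N(Ee^\theta+\bar Ee^{-\theta})+O(N^{-3})$. The pairs $(E,\bar E)$ converge, with multiplicities, to the joint spectrum of $(L_0-\frac c{24},\bar L_0-\frac c{24})$ in the diagonal model $\mathcal M_m$.*

*Proof.* For the homogeneous chain both paths have length zero. By Proposition 4.4, its limiting multiplicities are the coefficients of $\sum_a\chi_a(\tau)\chi_a(\tau')$. They do not depend on the subsequence, so 2 holds along the whole sequence.

For 1 it remains to control the other eigenvalues at complex $\theta$. The function $\log|Q/Q^0|$ is subharmonic and non-positive in the strip. Its value at $\theta$ is therefore at most its integral over $[-\frac12,\frac12]$ against harmonic measure, which has positive mass.

Jensen's inequality and Proposition 4.1 then give $\sum_Q|Q(\theta)|^M\le C$. They also show that the eigenvalues with $|Q|\le e^{-\Lambda/N}$ on that interval contribute $O(e^{-c_0\Lambda})$ to $Z$. Let $\Lambda\to\infty$. ∎

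For fixed $\gamma$, as $\alpha$ increases from 1 to $\pi/\gamma$, the theorem runs through every $m\geq3$ with $m<2\pi/\gamma+1$, in decreasing order.

## Conclusion

A single lattice model with positive weights has the full spectrum of the unitary minimal models on successive length scales, as the staircase picture predicts. The functional relations determine the conformal weights only modulo integers. Crossing symmetry, positivity and integrality determine the rest, and so replace both the string hypothesis and the completeness of the Bethe Ansatz.

The result concerns the elliptic model, in a joint limit of size and coupling. We have not treated the hyperbolic chain itself, the crossovers between plateaux, or correlation functions.

## Appendix A. Main notations

- $f(ax^{\pm1})=f(ax)f(a/x)$, and similarly for several signs.
- $f^\pm(\theta)=f(\theta\pm i\pi/2)$.
- $[j]_s=\sin(\pi js/h)/\sin(\pi s/h)$, with $h=m+1$ on arc I and $h=m$ on arc II.
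- Constants $C$ and $c_0$ do not depend on $\varepsilon$ or $N$.

## Appendix B. The auxiliary special functions

### B.1 The elliptic gamma function and the normalisation

We use
$$\Gamma(u)=\prod_{j,k\ge0}\frac{1-\mathsf p^{j+1}\mathsf q^{k+1}/u}{1-\mathsf p^j\mathsf q^ku},\qquad\Theta(u)=\prod_{j\ge0}(1-\mathsf q^ju)(1-\mathsf q^{j+1}/u),$$
so that $\Gamma(\mathsf pu)=\Theta(u)\Gamma(u)$. With $z=z(u)$,
$$\log\Gamma(z)=\sum_{j\ge1}\frac{z^j-(\rho^2/z)^j}{j(1-\mathsf p^j)(1-\mathsf q^j)},\qquad\log\kappa(u)=\sum_{j\ge1}\frac{z^{2j}-(\rho^2/z)^{2j}}{j(1-\mathsf p^j)(1-\mathsf q^j)(1+\rho^{2j})}.\tag{B.1}$$
This is the normalisation of [2], and $\kappa$ continues meromorphically.

The function
$$\sigma(u)=\tanh\frac u2\prod_{k\ge1}\tanh\frac{kK+u}2\tanh\frac{kK-u}2$$
satisfies $\sigma^+\sigma^-=1$ and $\sigma(u+K)=-\sigma(u)$. For real $u$, summing the Fourier series of $\sum_k1/\cosh(u-kK)$ gives
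$$i\sigma^-(u)=\exp i\Big(\frac{\pi u}K+\sum_{j\ge1}\frac{\sin(2\pi ju/K)}{j\cosh j\varepsilon}\Big).$$

The ratio $g(u)=\kappa(u+\omega)/\kappa(u)$ has
$$\log g(u)=-\sum_{j\ge1}\frac{z^{2j}+(\rho^2\mathsf q)^jz^{-2j}}{j(1-\mathsf q^j)(1+\rho^{2j})}.$$
It is therefore holomorphic and non-zero for $-\pi/2<\Im u<\pi$. Comparing series gives
$$g(u+\omega')=g(-u),\qquad g(u)g(u+2\eta)=\Theta(z^2),\qquad\frac{g(u+\omega')}{g(u)}=\frac{i\sqrt\rho\,\sigma^-(u)}z .\tag{B.2}$$

### B.2 Characters and theta series

Put $\nu=m(m+1)$ and $\iota=2m+1$. For $k$ modulo $2\nu$, let $\vartheta_k=\sum_{l\equiv k\ (2\nu)}q^{l^2/4\nu}$. With $k=(m+1)r-ms$ and the Dedekind function $\eta_D$,
$$\chi_{r,s}=\frac{\vartheta_k-\vartheta_{\iota k}}{\eta_D},\qquad\Delta_{r,s}-\frac c{24}=\frac{k^2}{4\nu}-\frac1{24}.$$
The labels with $r+s$ even index the distinct characters. The vector $\chi$ of these characters transforms [6] by
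$$\mathsf T=\operatorname{diag}e^{2\pi i(\Delta_{r,s}-c/24)},\qquad\mathsf S_{(r,s),(r',s')}=\sqrt{\frac8\nu}\,\sin\frac{\pi rr'}m\sin\frac{\pi ss'}{m+1}.$$

Let $\operatorname{sg}(k)$ be the sign of $\sin\frac{\pi k}m\sin\frac{\pi k}{m+1}$. When it is non-zero, the class $\{\pm k,\pm\iota k\}$ corresponds to a label $a(k)$. If $f$ transforms like $\chi$, then $F_k=\operatorname{sg}(k)\eta_Df_{a(k)}$ transforms like $(\vartheta_k)$.

We use the following theorem of Skoruppa ([20]; see [3, Lemma 2.1]). *Every holomorphic vector that transforms like $(\vartheta_k)$ and is holomorphic at the cusp is a linear combination of the forms*
$$\vartheta^{(d)}_k=\sum_{l\equiv-k\ (2d),\ \ l\equiv k\ (2\nu/d)}q^{l^2/4\nu},\qquad d\mid\nu .$$
Here $\vartheta^{(d)}=\vartheta^{(\nu/d)}$. With $g=\gcd(d,\nu/d)$, the least positive exponent of $\vartheta^{(d)}$ is $g^2/4\nu$. It occurs on a union of cosets of $(2\nu/g)\mathbb Z$. These unions are disjoint for distinct pairs $\{d,\nu/d\}$ with the same $g$.

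If $4\mid\nu$, let $\mathsf D$ be the permutation of labels that fixes the classes of odd $k$ and sends even $k$ to $k+\nu$. The form $\vartheta^{(2)}_k$ equals $\vartheta_k+\vartheta_{k+\nu}$ for even $k$ and vanishes for odd $k$. So $\chi^{\mathsf D}_a=\chi_{\mathsf Da}$ transforms like $\chi$.

## References

1. R. J. Baxter, *Exactly solved models in statistical mechanics*, Academic Press, 1982.
2. V. V. Bazhanov, S. M. Sergeev, *A master solution of the quantum Yang–Baxter equation and classical discrete integrable equations*, Adv. Theor. Math. Phys. 16 (2012) 65.
3. J. H. Bruinier, M. Schwagenscheidt, *Algebraic formulas for the coefficients of mock theta functions and Weyl vectors of Borcherds products*, J. Algebra 478 (2017) 38.
4. D. Bullock, J. Przytycki, *Multiplicative structure of Kauffman bracket skein module quantizations*, Proc. Amer. Math. Soc. 128 (2000) 923.
5. A. G. Bytsko, J. Teschner, *Quantization of models with non-compact quantum group symmetry. Modular XXZ magnet and lattice sinh-Gordon model*, hep-th/0602093.
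6. A. Cappelli, C. Itzykson, J.-B. Zuber, *The A-D-E classification of minimal and $A_1^{(1)}$ conformal invariant theories*, Comm. Math. Phys. 113 (1987) 1.
7. D. Chicherin, S. Derkachov, D. Karakhanyan, R. Kirschner, *Baxter operators with deformed symmetry*, Nucl. Phys. B 868 (2013) 652.
8. C. H. O. Chui, C. Mercat, W. Orrick, P. A. Pearce, *Integrable lattice realizations of conformal twisted boundary conditions*, Phys. Lett. B 517 (2001) 429.
9. S. É. Derkachov, K. K. Kozlowski, A. N. Manashov, *On the separation of variables for the modular XXZ magnet and the lattice Sinh-Gordon models*, DESY 18-088 (2018).
10. P. Dorey, G. Siviour, G. Takács, *Form factor relocalisation and interpolating renormalisation group flows from the staircase model*, arXiv:1412.8442.
11. P. Fendley, *Excited-state thermodynamics*, hep-th/9109021.
12. T. Hartman, C. Keller, B. Stoica, *Universal spectrum of 2d conformal field theory in the large c limit*, JHEP 09 (2014) 118.
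13. A. Klümper, P. A. Pearce, *Conformal weights of RSOS lattice models and their fusion hierarchies*, Physica A 183 (1992) 304.
14. M. Lässig, *Exact critical exponents of the staircase model*, hep-th/9202041.
15. S. Lukyanov, *Finite temperature expectation values of local fields in the sinh-Gordon model*, Nucl. Phys. B 612 (2001) 391.
16. W. Neumann, *Extended Bloch group and the Cheeger–Chern–Simons class*, Geom. Topol. 8 (2004) 413.
17. V. Pasquier, M. Gaudin, *The periodic Toda chain and a matrix generalization of the Bessel function recursion relations*, J. Phys. A 25 (1992) 5243.
18. V. Petkova, J.-B. Zuber, *Generalised twisted partition functions*, Phys. Lett. B 504 (2001) 157.
19. S. M. Sergeev, *Spectral equations and ground state for the modular sinh-Gordon model*, arXiv:2303.17725.
20. N.-P. Skoruppa, *Über den Zusammenhang zwischen Jacobiformen und Modulformen halbganzen Gewichts*, Bonner Math. Schriften 159 (1985).
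21. V. P. Spiridonov, *On the elliptic beta function*, Russian Math. Surveys 56 (2001) 185.
22. V. P. Spiridonov, S. O. Warnaar, *Inversions of integral operators and elliptic beta integrals on root systems*, Adv. Math. 207 (2006) 91.
23. J. Teschner, *On the spectrum of the Sinh-Gordon model in finite volume*, hep-th/0702214.
24. Al. B. Zamolodchikov, *Resonance factorized scattering and roaming trajectories*, preprint (1991); J. Phys. A 39 (2006) 12847.
25. Al. B. Zamolodchikov, *On the thermodynamic Bethe ansatz equation in the sinh-Gordon model*, hep-th/0005181.
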